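# Weyl's principle for WDC sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every length-preserving homeomorphism between WDC sets preserves all curvature measures, in every dimension and codimension. In particular, Federer's curvature measures of a set of positive reach depend only on its inner metric. We also prove that WDC sets are locally quasiconvex and that their inner isometries are automatically DC. This answers two questions of Fu, Pokorný and Rataj.

## 1. Introduction

A function is *DC* if it is a difference of convex functions, and a map is DC if its coordinates are. A set $A\subset\mathbb R^m$ is *WDC* if it is the zero set of an *aura*: a DC function $f\ge0$ whose Clarke gradients at points outside $A$ are bounded away from $0$ near each point of $A$. A closed set is *locally WDC* if it agrees with a WDC set near each of its points. Examples are sets of positive reach, arbitrary convex hypersurfaces and DC submanifolds.

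Pokorný and Rataj [PR] extended Federer's curvature measures $C_k(A,\cdot)$ [Fe] to these sets. We normalize them so that their totals are the intrinsic volumes, and put $C_k=0$ for $k>m$.

**Previous results.** Weyl [W] proved that the curvature measures of a smooth submanifold depend only on its inner metric. This principle is also known for:

- smooth manifolds with corners (Allendoerfer and Weil [AW]);
- convex surfaces in $\mathbb R^3$ (Aleksandrov [A]);
- piecewise flat spaces (Cheeger, Müller and Schrader [CMS]);
- subanalytic and other tame sets, under tame isometries (Fu [Fu2], Bröcker and Kuppe [BK]).

Bernig, Faifman and Solanes [BFS] proved a smooth pseudo-Riemannian version.

The closing section of Fu, Pokorný and Rataj [FPR] raises the problem for WDC sets. It also points out "a still more primitive obstacle": it was not known whether two points of a connected WDC set can be joined by a rectifiable path in the set. Cohen-Steiner and Commaret [CC] recently answered a different question from that section, on smooth approximation. I know of no earlier proof of Weyl's principle even for general sets of positive reach.

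**New results.** Let $\ell_A(x,y)$ be the infimum of the lengths of paths in $A$ from $x$ to $y$. Let $A\subset\mathbb R^m$ and $B\subset\mathbb R^n$ be locally WDC. Let $\varphi:U\to V$ be a homeomorphism between relatively open subsets of $A$ and $B$ that preserves the length of every path.

**Theorem A.** *For every $k$ and every Borel set $E$ relatively compact in $U$,*
$$C_k(B,\varphi(E))=C_k(A,E).$$

**Theorem B.** *Near each point of $U$, the map $\varphi$ is the restriction of a DC map $\mathbb R^m\to\mathbb R^n$.*

**Theorem C.** *Each point of $A$ has a neighbourhood in $A$ on which $\ell_A(x,y)\le\Lambda|x-y|$ for some constant $\Lambda$.*

By Theorem C, a connected locally WDC set is a geodesic space under $\ell_A$, with its usual topology. Hence Theorem A applies to every isometry of inner metrics.

**Method.** Pokorný and Zajíček [PZ] prove that the distance function of a planar WDC set is an aura. They show that this metrically defined function agrees with a DC function on each of finitely many pieces, and glue the pieces by the mixing lemma of [VZ]. They also express weak regularity through uniform descent directions.

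We apply the same scheme to $\varphi$. The planar classification used in [PZ] is replaced by an estimate for shortest paths that holds in all dimensions (Proposition 7). Once $\varphi$ is DC, its graph is WDC, and we can deform $A$ into $B$ through linear images of the graph.

**Conventions.** The intersection of a WDC set with almost every ball of a given radius is WDC [FPR, Theorem B(1)]. All three theorems are local, so **we assume that $A$ and $B$ are compact WDC sets**. Balls $B(x,r)$ are closed.

For convex $g$ put
$$D_g(x,y)=g(y)-g(x)-g'(x;y-x)\ge0 .$$
This is additive in $g$ and vanishes for affine $g$. For $0\le t\le1$,
$$0\le(1-t)g(x)+tg(y)-g(x+t(y-x))\le tD_g(x,y).\tag{1}$$

Every Lipschitz convex $g$ has an *$\varepsilon$-splitting* $g=\max(g_1,\dots,g_N)$, in which each $g_i$ is a linear function plus an $\varepsilon$-Lipschitz convex function. To get one, cover the slopes of $g$ by finitely many $\varepsilon$-balls. Let $g_i$ be the supremum of the supporting affine functions with slope in the $i$-th ball. Splitting by slopes is a familiar device in DC theory; compare [VZ, PRZ].

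## 2. Paths in moving WDC sets

Fix $L\ge1$. Given convex $L$-Lipschitz functions $f_1,f_2$ on $\mathbb R^m$, write $f=f_1-f_2$, $h=f_1+f_2$ and $Z=\{f=0\}$. Call the pair *$r$-tame* if:

- **(T1)** $\operatorname{dist}(u,Z)\le f(u)$ for all $u$;
- **(T2)** any $a,b\in Z$ with $|a-b|<r$ lie in a compact connected subset of $Z$ of diameter at most $L|a-b|$.

**Lemma 1.** *For some $L$ and $r_0>0$, the set $A$ has an aura $f=f_1-f_2$ with $(f_1,f_2)$ $r_0$-tame.*

*Proof.* Let $f_0$ be an aura. There are $\varepsilon>0$ and an open $O\supset A$ such that its Clarke gradients on $O\setminus A$ have norm at least $2\varepsilon$. By [PZ, Lemma 2.2], near each point of $O\setminus A$ the Clarke directional derivative in some fixed unit direction is at most $-\varepsilon$. A partition of unity gives a smooth field of norm at most $1$ on $O\setminus A$ along which $f_0$ decreases at rate at least $\varepsilon$.

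For $x$ near $A$, the trajectory from $x$ has length at most $f_0(x)/\varepsilon$ and ends in $A$. The same bound controls its tails, so the endpoint map is a continuous retraction (compare [PRZ]). Retracting segments gives (T2).

Let $A$ lie in the interior of $B(0,R)$. Choose a difference $\tilde f_0$ of Lipschitz convex functions that equals $f_0$ on $B(0,R+1)$. Then $f=M\max(\tilde f_0,|\cdot|-R)$ is an aura, and it satisfies (T1) for large $M$. ∎

Put $\Delta_h(x,u)=h(x)+h(2u-x)-2h(u)$. Convexity gives $D_h(u,x)\le\Delta_h(x,u)$, so (1) implies
$$f(u+\lambda(x-u))\le\lambda\big(f(x)+\Delta_h(x,u)\big)\qquad(u\in Z,\ 0\le\lambda\le1).\tag{2}$$
Since $h(x+z)=h(x)+h'(x;z)+o(|z|)$, we also have, for fixed $x$,
$$\Delta_h(x,u)=o(|u-x|)\qquad(u\to x).\tag{3}$$

An *$r$-tame family* on an interval $I$ consists of continuous functions $F_1,F_2$ on $I\times\mathbb R^m$ that form an $r$-tame pair at each time $s$. Write $G=F_1-F_2$, $F=F_1+F_2$ and $Z_s=\{G(s,\cdot)=0\}$. A *section* is a locally Lipschitz path $u$ with $u(s)\in Z_s$.

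**Lemma 2.** *Consider a tame family on $[a,b]$. Let $v$ be a Lipschitz vector field, and let $e(s,u)\ge0$ be continuous with at most linear growth in $u$. Suppose that for some $\lambda_0>0$,*
$$G(s+\lambda,u+\lambda v(u))\le\lambda e(s,u)\quad\text{whenever }u\in Z_s,\ 0<\lambda\le\min(\lambda_0,b-s).$$
*Then from each point of $Z_a$ there starts a section on $[a,b]$ with $|u'-v(u)|\le e(s,u)$ a.e.*

*Proof.* Use Moreau's catching-up scheme: from $u\in Z_s$, step to a point of $Z_{s+\lambda}$ nearest to $u+\lambda v(u)$. By (T1) the correction is at most $\lambda e(s,u)$. Gronwall's inequality makes the resulting polygons uniformly bounded and uniformly Lipschitz. Any uniform limit as $\lambda\to0$ is the required section. ∎

**Lemma 3.** *There are $\eta>0$ and $\Lambda\ge1$, depending only on $m,L$, with the following property. Consider a $2r$-tame family on $I=[a,b]$ and points $p\in Z_a$, $q\in Z_b$ with $|p-q|\le r$. Suppose that*
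$$|F_k(s,u)-F_k(s',u)|\le\eta\,(r+|u-p|)\,\frac{|s-s'|}{|I|}\qquad(k=1,2).$$
*Then some section joins $p$ to $q$ with speed at most $\Lambda r/|I|$.*

*Proof.* Normalize to $I=[0,1]$, $r=1$, $p=0$ and $F_k(0,0)=0$.

*Claim.* There are $\eta_0,\Lambda$ such that the hypotheses with $\eta_0$ yield a $\Lambda$-Lipschitz path from $p$ to $q$ of the following kind. It is a section outside finitely many disjoint open intervals, called gaps. The gaps have total length $1/2$, and on each gap the path is affine with speed at most $1$.

Suppose that data $(F_1^\nu,F_2^\nu,q_\nu)$ violate the claim for $\eta_0=1/\nu$ and $\Lambda=\nu$. Along a subsequence, $q_\nu\to q$ and $F_k^\nu(s,u)\to f_k(u)$ uniformly on compact sets. We have $\operatorname{dist}(q_\nu,Z_0^\nu)\le4/\nu$. Hence (T2) and Hausdorff compactness give a continuum $Y\subset\{f_1=f_2\}$ containing $0$ and $q$.

Let $h=f_1+f_2$. By (3), each $x\in Y$ has a radius $r_x\in(0,1]$ such that $\Delta_h(x,u)\le|u-x|/2$ on $B(x,3r_x)$. Connectedness gives $M\ge1$ and points $x_0=0,x_1,\dots,x_M=q$ and $y_1,\dots,y_M$ of $Y$ with
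$$y_i\in B(x_{i-1},r_{x_{i-1}})\cap B(x_i,r_{x_i}).$$
Divide $[0,1]$ into $M+1$ gaps of length $l=1/(2M+2)$, alternating with intervals $I_1,\dots,I_M$ of length $1/(2M)$. Fix $K\ge1$ with $2\exp(-K/(8M))\le l/4$.

At the midpoint $s_i$ of $I_i$, take a point of $Z^\nu_{s_i}$ nearest to $y_i$. By (T1) it tends to $y_i$. Starting there, apply Lemma 2 with $v(u)=K(x_i-u)$. By (2) we may take
$$e(s,u)=K\big(G^\nu(s,x_i)+\Delta_{F^\nu(s,\cdot)}(x_i,u)\big)+\tfrac2\nu(1+|u|+|x_i|).$$
On $B(x_i,3r_{x_i})$ this is at most $K|u-x_i|/2+o(1)$, uniformly as $\nu\to\infty$. There we get
$$\tfrac{d}{ds}|u-x_i|\le-\tfrac K2|u-x_i|+o(1).$$
For large $\nu$ the section therefore stays in that ball, has speed at most $5K$, and is within $l/2$ of $x_i$ at the right end of $I_i$.

In the same way, run backwards from $s_i$ towards $x_{i-1}$. Then fill the gaps affinely. This gives a $5K$-Lipschitz path as in the claim for all large $\nu$, a contradiction.

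Now put $\eta=\eta_0/(1+\Lambda)$. A gap of length $l\le1$ begins at a point $p'$ with $|p'|\le\Lambda$, and
$$\eta(1+|u|)\le\eta_0(l+|u-p'|)/l .$$
So the claim applies again on that gap, with $r=l$. Iterating gives $\Lambda$-Lipschitz paths from $p$ to $q$ whose gaps have total length $2^{-j}$. They converge to a section. ∎

The next proposition contains Theorem C.

**Proposition 4.** *If $x,y\in A$ and $|x-y|\le r_0/2$, then $\ell_A(x,y)\le\Lambda|x-y|$. For fixed $x\in A$, we have $\ell_A(x,y)=(1+o(1))|x-y|$ as $y\to x$ in $A$.*

*Proof.* The first statement is Lemma 3 for the constant family from Lemma 1.

For the second, apply Lemma 2 on successive unit intervals, starting at $y$, with $v(u)=x-u$ and $e=\Delta_h(x,u)$. Let $0<\delta<1$. If $y$ is close to $x$, then (3) gives
$$|u'|\le(1+\delta)|u-x|,\qquad \tfrac d{ds}|u-x|\le-(1-\delta)|u-x|.$$
So the path converges to $x$ and has length at most $\frac{1+\delta}{1-\delta}|x-y|$. ∎

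Shortest paths between nearby points now exist by the Arzelà–Ascoli theorem.

## 3. A length bound

The next lemma is related to the rectifiability of self-contracted curves [MP, ST]. Its constant does not depend on the number of points.

**Lemma 5.** *Let $w_j\in\mathbb R^d$ be a finite sequence, and let $a_j$ be $K$-Lipschitz affine functions, where $K\ge1$. Suppose that*
$$d_j:=a_j(w_j)\ge0,\qquad a_i(w_j)\le0\ \ (i>j),\qquad|w_{j+1}-w_j|\le K(d_j+d_{j+1}).$$
*Then $\sum_jd_j\le C(d,K)\max_{i,j}a_i(w_j)$.*

*Proof.* Put $R=\sum d_j$. The polygon through the $w_j$ has length at most $2KR$.

Let $w^1,\dots,w^p$ be a subsequence. Let $b_1,\dots,b_p$ be affine functions with slopes within $\varepsilon$ of one vector, such that $b_{\alpha+1}(w^\alpha)\le0$. Then
$$b_1(w^{\alpha+1})-b_1(w^\alpha)\ge b_{\alpha+1}(w^{\alpha+1})-2\varepsilon|w^{\alpha+1}-w^\alpha|.$$
Summing gives
$$b_1(w^p)\ge\sum_\alpha b_\alpha(w^\alpha)-4\varepsilon KR.\tag{4}$$

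We show by induction on $k$ that there are $\varepsilon_k\in(0,1]$ and $c_k\in(0,1]$, depending only on $d,K$, with this property: if all slopes lie within $\varepsilon_k$ of an affine $k$-plane, then $\max a_i(w_j)\ge c_kR$. The case $k=d$ is the lemma. For $k=0$, (4) gives $\varepsilon_0=1/(8K)$ and $c_0=1/2$.

Let $k\ge1$. Suppose the slopes lie within $\varepsilon_k\le\varepsilon_{k-1}/2$ of a $k$-plane $P$. Call an interval of indices *thin* if its slopes lie within $\varepsilon_{k-1}$ of some $(k-1)$-plane. Working from the left, cut the indices into shortest possible non-thin intervals, called blocks, and a thin or empty remainder. If the remainder carries at least half of $R$, use the induction hypothesis. So assume that the blocks carry at least $R/2$.

Consider a block on which the $d_j$ sum to $r$. Either its last term is at least $r/2$, or the preceding thin interval has sum at least $r/2$. In both cases the block contains $i,j$ with $a_i(w_j)\ge c_{k-1}r/2$. Also $a_l(w_j)\ge-2K^2r$ for every $l$ in the block. Hence there is $\theta=\theta(c_{k-1},K)\in(0,1)$ such that every function
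$$b=(1-\theta)a_i+\theta a,\qquad a\in\operatorname{conv}\{a_l:l\text{ in the block}\},$$
satisfies $b(w_j)\ge c_{k-1}r/4$.

Project the slopes orthogonally to $P$. Since the block is not thin, the convex hull of its projected slopes has width at least $\varepsilon_{k-1}$ in $P$. By John's theorem it contains a $k$-ball of radius $\varepsilon_{k-1}/(2k)$. So the projected slopes of the functions $b$ cover a $k$-ball of radius $\rho=\theta\varepsilon_{k-1}/(2k)$.

Fix a $\rho$-net of $P\cap B(0,K+1)$ with at most $N$ points, where $N$ does not depend on $\varepsilon_k$. In each block choose $b$ whose projected slope is a net point. Some net point is chosen by blocks of total sum at least $R/(2N)$. Applying (4) to these blocks gives
$$\max a_i(w_j)\ge\frac{c_{k-1}R}{8N}-4\varepsilon_kKR .$$
Choosing $\varepsilon_k$ small completes the induction. ∎

**Corollary 6.** *Let $\Phi_0\ge\dots\ge\Phi_p$ be convex $K$-Lipschitz functions on $\mathbb R^m$. Let $z_0,\dots,z_{p-1}\in\mathbb R^m$ and $d_j=(\Phi_j-\Phi_{j+1})(z_j)$. If $|z_{j+1}-z_j|\le K(d_j+d_{j+1})$ for all $j$, then*
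$$\sum_jd_j\le C(m,K)\max_j(\Phi_0-\Phi_p)(z_j).$$

*Proof.* Let $l_j$ be an affine function supporting $\Phi_j$ at $z_j$. Apply Lemma 5, with a larger $K$, to $w_j=(z_j,\Phi_{j+1}(z_j))$ and $a_j(z,c)=l_j(z)-c$. The last coordinates of $w_j$ and $w_{j+1}$ differ by at most $d_{j+1}+K|z_{j+1}-z_j|$. Moreover $a_i(w_j)\le(\Phi_i-\Phi_{j+1})(z_j)$. This is nonpositive for $i>j$, and it never exceeds $(\Phi_0-\Phi_p)(z_j)$. ∎

## 4. Shortest paths follow chords

The following estimate plays the role that Federer's tangent cone inequality [Fe, Theorem 4.18] plays for sets of positive reach.

**Proposition 7.** *There are $r_1>0$ and a Lipschitz convex function $H_A$ on $\mathbb R^m$ with the following property. If $\gamma:[0,1]\to A$ is a constant speed shortest path from $x$ to $y$, and $|x-y|\le r_1$, then*
$$|\gamma(t)-x-t(y-x)|\le tD_{H_A}(x,y)\qquad(0\le t\le1).$$

*Proof.* Take $f_1,f_2,h$ from Lemma 1. Parameters $\varepsilon\in(0,1)$ and $M\in\mathbb N$ will be fixed in Step 4 in terms of $m,L$. **Constants $C,C_1$ depend only on $m,L$, and not on these parameters.**

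Take an $\varepsilon$-splitting $h=\max(h_1,\dots,h_N)$ and put $H=h+\sum h_i$. Let $x\ne y$, and let $D$ satisfy
$$D_H(x,y)<D\le(2\operatorname{Lip}H+1)|x-y|.$$
Translate and subtract constants so that $x=0$ and $f_1(0)=f_2(0)=0$.

**Step 1: a change of variables.** For $s\ge0$ put
$$F_k(s,z)=(1+s)f_k\Big(\frac z{1+s}\Big).$$
This is an $r_0$-tame family with $Z_s=(1+s)A$. Each $F_k$ is convex and nonincreasing in $s$. Their sum satisfies
$$F(0,z)-F(\infty,z)=D_h(0,z)\le D+4L|z-y|.\tag{5}$$

The path $u(s)=(1+s)\gamma(1/(1+s))$ is a section with $u(0)=y$ and $|u|\le\Lambda|y|$.

Conversely, let $z$ be a bounded section on $[s_0,\infty)$ and put $t_0=1/(1+s_0)$. Then $\zeta(t)=tz(1/t-1)$ is a path in $A$ starting at $0$. The identity $|\zeta'|^2=\frac d{dt}(t|z|^2)+t^{-2}|z'|^2$ gives
$$\int_0^{t_0}|\zeta'|^2\,dt=t_0|z(s_0)|^2+\int_{s_0}^\infty|z'|^2\,ds.$$
Constant speed shortest paths minimize the left side. Hence $u$ minimizes the *energy* $\int_{s_0}^\infty|z'|^2$ among bounded sections with $z(s_0)=u(s_0)$.

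**Step 2: two competitors.** For $j\in\mathbb Z$ put
$$\Phi_j=F(2^{j-1},\cdot)+F(2^j,\cdot),\qquad\delta_j=\Phi_j-\Phi_{j+1}=F(2^{j-1},\cdot)-F(2^{j+1},\cdot)\ge0.$$
These functions are $4L$-Lipschitz, and $\Phi_j$ is convex.

*Waiting. From any $z\in Z_{2^j}$ there starts a section on $[2^j,2^{j+1}]$ with speed at most $C2^{-j}\delta_j(z)$.*

Indeed, convexity in $s$ gives $|\partial_sG|\le|\partial_sF|\le2^{1-j}\delta_j$ on this interval. Apply Lemma 2 with $v=0$ and $e=2^{1-j}\delta_j$, and then Gronwall's inequality.

*Returning. If $s>0$, $z\in Z_s$ and $r:=|z-y|+D\le r_0/4$, then from $z$ there starts a bounded section on $[s,\infty)$ with energy at most $Cr^2/s$.*

Indeed, put $\sigma_i=(1+\eta/(4L))^is$ and $v_0=z$. For $i\ge1$, (5) gives $G(\sigma_i,y)\le D$, so we can choose $v_i\in Z_{\sigma_i}\cap B(y,D)$. For $\sigma\ge\sigma_i$, convexity and (5) give
$$|\partial_sF_k(\sigma,w)|\le4L(2r+|w-v_i|)/\sigma_i.$$
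Lemma 3, with $2r$ in place of $r$, joins $v_i$ to $v_{i+1}$ with speed at most $Cr/\sigma_i$. Summing the energies proves the assertion.

Now write
$$u_j=u(2^j),\qquad E_j=\int_{2^j}^\infty|u'|^2,\qquad\rho_j=D/\varepsilon+\sup_{i\le j}|u_i-y|.$$
We have $\rho_j\le D/\varepsilon+(\Lambda+1)|y|$. Choose $r_1$ so small that this bound is at most $r_0/12$. Then every use of returning below is allowed.

Returning from $u_j$ gives $E_j\le C\rho_j^22^{-j}$. By the Cauchy–Schwarz inequality,
$$|u(s)-u_j|\le(sE_j)^{1/2}\quad(s\ge2^j),\qquad\rho_{j+i}\le C_12^{i/2}\rho_j\quad(i\ge0).\tag{6}$$
Our goal is to bound $\sup_j\rho_j$ by a constant times $D$.

**Step 3: windows.** Call a pair of integers $a<b$ a *window* if $b$ is the first index with $\rho_b\ge2\rho_a$. For a window put $R=2\rho_b$ and $c=b+M$. Since $\rho_b>\rho_{b-1}$, the supremum defining $\rho_b$ is attained at $b$. Together with (6), this gives
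$$|u_b-u_a|\ge\rho_b-\rho_a\ge R/4,\qquad\rho_b\le3C_1\rho_a.\tag{7}$$

Put $k_i=-h_i(0)\ge0$. We claim that *for every window, the interval*
$$J(a,b)=[\varepsilon R2^{-c},\ 10LR2^{-a}]$$
*contains one of $k_1,\dots,k_N$.*

Suppose it does not. Let $z\in B(y,R)$ and put $F^i(s)=(1+s)h_i(z/(1+s))$. The function $F^i(s)+k_is$ is nonincreasing, and its total decrease is
$$D_{h_i}(0,z)\le D+2\varepsilon R\le3\varepsilon R.$$
Take $s=2^{a-1}$ and choose $i$ with $F^i(s)=F(s,z)$. By (5),
$$k_is\le F^i(0)-F^i(s)\le F(0,z)-F(s,z)\le5LR.$$
Since $k_i\notin J(a,b)$, it follows that $k_i2^c<\varepsilon R$. Therefore
$$F(s,z)-F(2^c,z)\le F^i(s)-F^i(2^c)\le4\varepsilon R.$$
We have shown that
$$\Phi_a-\Phi_c\le8\varepsilon R\quad\text{on }B(y,R).\tag{8}$$

**Step 4: (8) contradicts minimality.** Fix $j$ with $a\le j<b$. Start at $z_j=u_j\in B(y,R/2)$ and wait repeatedly, obtaining points $z_l\in Z_{2^l}$ for $j\le l\le c$. With $d_l=\delta_l(z_l)$ we have $|z_{l+1}-z_l|\le Cd_l$. Corollary 6 gives
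$$\sum_{i=j}^ld_i\le C\max_{j\le i\le l}(\Phi_j-\Phi_{l+1})(z_i)\qquad(j\le l<c).\tag{9}$$
If $z_j,\dots,z_l\in B(y,R)$, then (8) and (9) give $|z_{l+1}-u_j|\le C\varepsilon R$. For small $\varepsilon$, induction shows that all the $z_l$ lie in $B(y,R)$.

Complete this competitor by returning from $z_c$. Minimality yields
$$E_j\le CR^22^{-c}+C\sum_{l=j}^{c-1}2^{-l}d_l^2 .$$
At least one of the two terms on the right is at least $E_j/2$.

*Case (i): the first term is.* Then (6) gives $|u_b-u_j|\le C2^{-M/2}R$.

*Case (ii): the second term is.* Put $\lambda_l=\sum_{i=j}^l|u_{i+1}-u_i|$. Young's convolution inequality and the Cauchy–Schwarz inequality give
$$\sum_{l\ge j}2^{-l}\lambda_l^2\le C\sum_{i\ge j}2^{-i}|u_{i+1}-u_i|^2\le CE_j\le C\sum_{l=j}^{c-1}2^{-l}d_l^2.$$
So $\lambda_l\le Cd_l$ for some $l\in[j,c-1]$. Put $j'=l+1$, and let $w\in B(y,R)$ be a point $z_i$ attaining the maximum in (9). Then
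$$|w-u_j|+\sum_{i=j}^{j'-1}|u_{i+1}-u_i|\le C(\Phi_j-\Phi_{j'})(w).\tag{10}$$

Start from $j_0=a$ and repeat the step $j\mapsto j'$ until $j\ge b$ or Case (i) occurs. This gives indices $j_0<\dots<j_p\le c$ and points $w_0,\dots,w_{p-1}\in B(y,R)$. By (10), these points and the functions $\Phi_{j_0},\dots,\Phi_{j_p}$ satisfy the hypothesis of Corollary 6. That corollary, (8) and (10) give
$$\sum_{i=a}^{j_p-1}|u_{i+1}-u_i|\le C\varepsilon R .$$
If $j_p<b$, add the bound from Case (i). In either event,
$$|u_b-u_a|\le C(\varepsilon+2^{-M/2})R.$$
Fix $\varepsilon$ small and $M$ large so that this contradicts (7). The claim of Step 3 follows.

**Step 5: counting windows.** Let $(a,b)$ and $(a',b')$ be windows with $a'\ge b+M'$. By (6) and (7),
$$\max J(a',b')\le C2^{-M'/2}\rho_b2^{-b},\qquad\min J(a,b)=2^{1-M}\varepsilon\rho_b2^{-b}.$$
Fix $M'$ so large that the two intervals must be disjoint.

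Since $u(s)\to y$ as $s\to0$, there is $a_1$ with $\rho_{a_1}\le2D/\varepsilon$. As long as a window $(a_\nu,b_\nu)$ exists, put $a_{\nu+1}=b_\nu+M'$. By Step 3 this produces at most $N$ windows. By (6) and (7), $\rho_{a_{\nu+1}}\le3C_1^22^{M'/2}\rho_{a_\nu}$. When the process stops at $a_\nu$, we have $\rho_j<2\rho_{a_\nu}$ for every $j$.

Using (6) between dyadic times, we conclude that $|u(s)-y|\le C'D$ for all $s$, with $C'$ independent of $x,y,D$. Let $D\downarrow D_H(x,y)$ and put $H_A=C'H$. ∎

## 5. Proof of Theorem B

Fix $x_0\in U$ and a small relatively open neighbourhood $A_0\subset U$ of $x_0$. Let $x,y\in A_0$. By Proposition 4, shortest paths from $x$ to $y$ stay in $U$, and shortest paths from $\varphi(x)$ to $\varphi(y)$ stay in $V$. So $\varphi$ maps the former to the latter, and
$$\ell_B(\varphi(x),\varphi(y))=\ell_A(x,y).\tag{11}$$
In particular, $x\mapsto\hat x=(x,\varphi(x))$ is $K$-Lipschitz on $A_0$ for some $K$.

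Put $P(z_1,z_2)=H_A(z_1)+H_B(z_2)$ on $\mathbb R^m\times\mathbb R^n$. For a constant speed shortest path $\gamma$ from $x$ to $y$, Proposition 7 applied in $A$ and in $B$ gives
$$|\widehat{\gamma(t)}-\hat x-t(\hat y-\hat x)|\le tD_P(\hat x,\hat y).\tag{12}$$
Fix a coordinate $\psi=\langle e,\varphi\rangle$ of $\varphi$, where $|e|=1$.

**Step 1: finitely many DC pieces.** Put $M=2+4K$ and take a $(1/M)$-splitting $P=\max_iP_i$. Thus $MP_i$ is a linear function plus a convex $1$-Lipschitz function $g_i$. The finitely many relatively closed sets $\{x\in A_0:P_i(\hat x)=P(\hat x)\}$ cover $A_0$. Hence their relative interiors $O_i$ have dense union. For $x,y\in O_i$ we have $P'(\hat x;\cdot)\ge P_i'(\hat x;\cdot)$, and so
$$MD_P(\hat x,\hat y)\le D_{g_i}(\hat x,\hat y).\tag{13}$$

Consider the $2K$-Lipschitz function $\theta_\pm(x)=g_i(\hat x)\pm\psi(x)$, for either sign. Given $x_1\in O_i$, minimize $\theta_\pm+|\cdot-x_1|^2/\lambda$ over a compact neighbourhood of $x_1$ in $O_i$. A minimizer $x$ satisfies $|x-x_1|\le2K\lambda$, so it is a relative interior point for small $\lambda$. With $p=2(x_1-x)/\lambda$ we have $|p|\le4K$ and
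$$\theta_\pm(x')\ge\theta_\pm(x)+\langle p,x'-x\rangle-|x'-x|^2/\lambda\tag{14}$$
for $x'\in A$ near $x$. Such points $x$ are dense in $O_i$.

The function $g(z)=g_i(z)\pm\langle e,z_2\rangle-\langle p,z_1\rangle$ is convex and $M$-Lipschitz. Let $y\in O_i$. Put $x'=\gamma(t)$ in (14), use (12), divide by $t$, and let $t\to0$. This gives $g'(\hat x;\hat y-\hat x)\ge-MD_P(\hat x,\hat y)$. By (13),
$$g(\hat y)-g(\hat x)=g'(\hat x;\hat y-\hat x)+D_{g_i}(\hat x,\hat y)\ge0.$$
In other words, $\theta_\pm(y)\ge\theta_\pm(x)+\langle p,y-x\rangle$ for all $y\in O_i$.

The supremum of these affine functions is a Lipschitz convex extension of $\theta_\pm|_{O_i}$ to $\mathbb R^m$. Hence $\psi=(\theta_+-\theta_-)/2$ agrees on $A_0\cap\overline{O_i}$ with a difference $\psi_i$ of Lipschitz convex functions. The sets $A_0\cap\overline{O_i}$ cover $A_0$.

**Step 2: mixing.** The mixing lemma [PZ, Lemma 2.1(iv)] says that a continuous selection of finitely many DC functions on an open convex set is DC. We adapt it to $A$ by using shortest paths in place of segments.

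Put $\chi_{jl}=|\psi_j-\psi_l|$. Choose a Lipschitz convex function $k$ such that $k-H_A$, all $k\pm\psi_j$, and all $k\pm\chi_{jl}$ are convex. Let $A_1$ be a relatively open neighbourhood of $x_0$ such that shortest paths between its points stay in $A_0$.

Let $x\in O_i\cap A_1$ and $y\in A_1$, joined by $\gamma$ as above. The sets
$$T_j=\{t\in(0,1]:\psi(\gamma(t))=\psi_j(\gamma(t))\}$$
form a finite relatively closed cover of $(0,1]$, and $T_i\ne\emptyset$. If $t\in T_j\cap T_l$, then $\chi_{jl}(\gamma(t))=0$. Convexity of $k-\chi_{jl}$, (1) and Proposition 7 then give
$$(1-t)\chi_{jl}(x)+t\chi_{jl}(y)\le\chi_{jl}(x+t(y-x))+tD_k(x,y)\le(1+\operatorname{Lip}\chi_{jl})\,tD_k(x,y).$$
So $\chi_{jl}(y)\le(1+\operatorname{Lip}\chi_{jl})D_k(x,y)$ whenever $T_j$ meets $T_l$.

Since $(0,1]$ is connected, a chain of distinct, successively intersecting sets $T_j$ leads from $T_i$ to one containing $1$. Hence $|\psi(y)-\psi_i(y)|\le CD_k(x,y)$, with $C$ independent of $x,y$. It follows that
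$$\psi(y)+(C+1)k(y)\ge(\psi_i+k)(y)+C\big(k(x)+k'(x;y-x)\big)\qquad(y\in A_1),$$
with equality at $y=x$.

The right side is convex in $y\in\mathbb R^m$, with a uniform Lipschitz bound. Its supremum over all admissible $(i,x)$ is a Lipschitz convex function. By density, it equals $\psi+(C+1)k$ on $A_1$. Thus each coordinate of $\varphi|_{A_1}$ extends to a difference of Lipschitz convex functions on $\mathbb R^m$. ∎

## 6. Proof of Theorem A

### Normal cycles

We use the following established facts; see [Fu1], [Fu2, §1], [PR] and [FPR, §2], and also [CC, §6] for the mass bound. Coordinates on $\mathbb R^d\times\mathbb R^d$ are $(x,\xi)$.

**(N1)** A DC function $f$ on $\mathbb R^d$ has a unique *differential cycle* $\mathbb D(f)$. This is a closed, Lagrangian, locally integral $d$-current, of finite mass over compact subsets of $\mathbb R^d$, such that
$$\mathbb D(f)(\psi\,dx_1\wedge\dots\wedge dx_d)=\int\psi(x,\nabla f(x))\,dx$$
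for all test functions $\psi$. It is supported in the graph of the Clarke gradient. If $f$ is a difference of $L$-Lipschitz convex functions, its mass over a ball is bounded in terms of $d$, $L$ and the radius.

**(N2)** Let $f$ be an aura of a compact set $X$. Suppose its Clarke gradients have norm at least $\varepsilon$ on $O\setminus X$, where $O\supset X$ is open. Then on $O\times\{|\xi|<\varepsilon\}$ the current $\mathbb D(f)$ equals the *conic normal cycle* $\mathbf N(X)$, the sum of $X\times\{0\}$ and the cone over the normal cycle of $X$. The current $\mathbf N(X)$ is closed, Lagrangian, supported in $X\times\mathbb R^d$, and invariant under positive dilations of $\xi$. It annihilates $\xi\cdot dx$. Its part over an open set $W$ depends only on $X\cap W$.

Put
$$\rho=e^{-\pi|\xi|^2},\qquad\theta_i=d\xi_i+\lambda\,dx_i,\qquad\Theta=\theta_1\wedge\dots\wedge\theta_d.$$
In polar coordinates for $\xi$, the usual definition of the curvature measures by the Lipschitz–Killing forms becomes
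$$\sum_k\lambda^k\int\beta\,dC_k(X,\cdot)=\mathbf N(X)\big(\beta(x)\,\rho\,\Theta\big).\tag{15}$$
This is a local form of Hadwiger's formula for the Wills functional. The mass of $\mathbf N(X)$ grows polynomially in $|\xi|$, so Stokes' theorem applies to forms with Gaussian decay.

Uniqueness in (N1) has three consequences.

- **(a)** If $T$ is a positive diagonal matrix, then $\mathbf N(TX)$ is the image of $\mathbf N(X)$ under $(x,\xi)\mapsto(Tx,T^{-1}\xi)$.
- **(b)** The differential cycle of $f(x)+\|y\|_1$ is a product. So $\mathbf N(X\times\{0\})=\mathbf N(X)\times(\{0\}\times\mathbb R^n)$. By (15), $X$ and $X\times\{0\}$ have the same curvature measures.
- **(c)** If the two convex components of $f_t$ are uniformly Lipschitz and converge locally uniformly to those of $f$, then $\mathbb D(f_t)\to\mathbb D(f)$ with locally bounded masses. Indeed, the gradients converge a.e., so every limit given by Federer–Fleming compactness has the defining properties of $\mathbb D(f)$.

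### A variation formula

**Lemma 8.** *Let $X\subset\mathbb R^d$ be a compact WDC set, $d\ge2$, and let $W$ be open. Let $Q=\operatorname{diag}(q_i)$ satisfy $\langle Qa,a\rangle=0$ for all $a$ in the tangent cone $\operatorname{Tan}(X,x)$ and all $x\in X\cap W$. Put $T_s=(I+sQ)^{1/2}$. Then for every $k$ and every $\beta\in C_c^\infty(W)$,*
$$\frac d{ds}\Big|_{s=0}\int\beta\circ T_s^{-1}\,dC_k(T_sX,\cdot)=0.$$

*Proof.* Let $\iota_i$ denote contraction with $\partial/\partial\xi_i$, and put $\Theta_i=\iota_i\Theta$ and $\Theta_{ij}=\iota_j\iota_i\Theta$. These forms are closed, and
$$\theta_k\wedge\Theta_i=\delta_{ki}\Theta,\qquad\theta_k\wedge\theta_l\wedge\Theta_{ij}=(\delta_{ki}\delta_{lj}-\delta_{kj}\delta_{li})\Theta.$$
The derivative at $s=0$ of the pullback of $\rho\Theta$ by $(T_sx,T_s^{-1}\xi)$ is
$$\omega=\rho\sum_iq_i\Big(\big(\pi\xi_i^2-\tfrac12\big)\Theta+\lambda\,dx_i\wedge\Theta_i\Big).$$
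By (a) and (15), it suffices to prove $\mathbf N(X)(\beta\omega)=0$. Define
$$\sigma=-\tfrac12\rho\sum_iq_i\xi_i\Theta_i,\qquad\kappa=\rho\sum_{i,j}q_i\,(\partial_j\beta)\,dx_i\wedge\Theta_{ij}.$$
We show that on almost every tangent plane $\Pi$ of $\mathbf N(X)$ over $W$,
$$\beta\omega=d\Big(\beta\sigma-\frac\kappa{4\pi}\Big).\tag{16}$$
Since $\mathbf N(X)$ is closed, this proves the lemma.

Almost every such $\Pi$ is Lagrangian, annihilates $\xi\cdot dx$, and lies in the tangent cone of the support of $\mathbf N(X)$. So the linear space $dx(\Pi)$ lies in $\operatorname{Tan}(X,x)$. By polarization, the bilinear form $Q$ vanishes on it.

The determinant of $\theta=(\theta_i):\Pi\to\mathbb R^d$ is a polynomial in $\lambda$. It is nonzero at $\lambda=\sqrt{-1}$, because $\Pi$ is Lagrangian. Both sides of (16) are polynomial in $\lambda$, so we may assume that $\lambda$ is real and $\theta|_\Pi$ is invertible.

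On $\Pi$ write $dx=S\theta$. The matrix $S$ is symmetric because $\Pi$ is Lagrangian. Its range is $dx(\Pi)$, so $SQS=0$, and hence $QS$ is nilpotent. Thus on $\Pi$,
$$SQS=0,\qquad\operatorname{tr}(QS)=0,\qquad\xi\cdot d\xi=\xi\cdot\theta.$$
These identities give
$$\omega=\rho\big(\pi\langle Q\xi,\xi\rangle-\tfrac12\operatorname{tr}Q\big)\Theta=d\sigma,\qquad d\beta\wedge\sigma=-\tfrac12\rho\,\langle Q\xi,S\nabla\beta\rangle\,\Theta.$$
With $\beta''$ denoting the Hessian, they also give
$$\begin{aligned}d\kappa&=\rho\Big(\operatorname{tr}(\beta''SQS)-\operatorname{tr}(\beta''S)\operatorname{tr}(QS)-2\pi\langle Q\xi,S\nabla\beta\rangle+2\pi\langle\xi,\nabla\beta\rangle\operatorname{tr}(QS)\Big)\Theta\\&=-2\pi\rho\,\langle Q\xi,S\nabla\beta\rangle\,\Theta=4\pi\,d\beta\wedge\sigma.\end{aligned}$$
This proves (16). ∎

### Deforming $A$ into $B$

Fix $x_0\in U$. By Section 5 there are maps $\tilde\varphi$ and $\tilde\psi$ whose coordinates are differences of Lipschitz convex functions, and which extend $\varphi$ near $x_0$ and $\varphi^{-1}$ near $\varphi(x_0)$ respectively. Put
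$$\Gamma=\{(x,\tilde\varphi(x)):x\in A\},\qquad\Gamma'=\{(\tilde\psi(y),y):y\in B\}.$$
In some open neighbourhood $W$ of $(x_0,\varphi(x_0))$, both sets coincide with the graph of $\varphi$. We use the classical interpolation between two isometric embeddings,
$$L_t(x,y)=(\sqrt{1-t}\,x,\sqrt t\,y).$$

**The endpoints.** Let $f$ be the aura from Lemma 1, and put
$$f_t(x,y)=f(x')+\|y-\sqrt t\,\tilde\varphi(x')\|_1,\qquad x'=x/\sqrt{1-t}.$$
This nonnegative DC function has zero set $L_t\Gamma$. Choose $\varepsilon\in(0,1)$ so that the Clarke gradients of $f$ have norm at least $2\varepsilon$ near $A$ and off $A$.

Let $t$ be small, let $x$ lie in a fixed small neighbourhood of $A$, and let $(x,y)\notin L_t\Gamma$. If $y\ne\sqrt t\,\tilde\varphi(x')$, every Clarke gradient of $f_t$ at $(x,y)$ has a $y$-coordinate equal to $\pm1$. Otherwise $x'\notin A$, and the $x$-component of every Clarke gradient has norm at least $2\varepsilon-O(\sqrt t)\ge\varepsilon$.

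So for small $t\ge0$, the function $f_t$ is an aura, and (N2) applies with $O$ and $\varepsilon$ independent of $t$. In particular $\Gamma$ and all $L_t\Gamma$ with $0<t<1$ are WDC, since they are invertible linear images of one another.

The identity $|g_1-g_2|=2\max(g_1,g_2)-(g_1+g_2)$ shows that (c) applies as $t\to0$. By (N2) and conic invariance, $\mathbf N(L_t\Gamma)\to\mathbf N(A\times\{0\})$, with uniformly polynomial mass growth. By (15) and (b), the measures $C_k(L_t\Gamma,\cdot)$ converge weakly to $C_k(A,\cdot)$, with bounded total variations. The same argument applies to $\Gamma'$ and $B$ as $t\to1$.

For $\beta\in C_c^\infty(W)$ and $0<t<1$, locality allows us to define
$$w(t)=\int\beta\circ L_t^{-1}\,dC_k(L_t\Gamma,\cdot)=\int\beta\circ L_t^{-1}\,dC_k(L_t\Gamma',\cdot).$$
On $L_t\Gamma$ the integrand equals $\beta(x',\tilde\varphi(x'))$, which converges locally uniformly as $t\to0$. The situation on $L_t\Gamma'$ as $t\to1$ is symmetric. Therefore
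$$w(0+)=\int\beta(x,\tilde\varphi(x))\,C_k(A,dx),\qquad w(1-)=\int\beta(\tilde\psi(y),y)\,C_k(B,dy).\tag{17}$$

**Constancy.** By (11) and Proposition 4, for each $x\in U$,
$$\frac{|\varphi(y)-\varphi(x)|}{|y-x|}\to1\qquad(y\to x,\ y\in A).$$
Hence every tangent vector $(a,b)$ of $\Gamma$ at a point of $W$ satisfies $|a|=|b|$. So Lemma 8 applies to the set $L_t\Gamma$, the open set $L_tW$, the function $\beta\circ L_t^{-1}$, and
$$Q=\Big(-\frac1{1-t}I_m\Big)\oplus\Big(\frac1tI_n\Big).$$
Since $T_sL_t=L_{t+s}$, it gives $w'(t)=0$ for all $t\in(0,1)$.

Thus the two integrals in (17) are equal for every $\beta\in C_c^\infty(W)$. This says that $\varphi$ carries $C_k(A,\cdot)$ to $C_k(B,\cdot)$ near $x_0$. Since $x_0\in U$ was arbitrary, Theorem A follows. ∎
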